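# Purity of the non-smooth locus in relative dimension at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\colon X\to Y$ be a dominant morphism of complex varieties of relative dimension $n$, with $Y$ smooth and $X$ normal and $\mathbb Q$-Gorenstein. We prove that every irreducible component of the non-smooth locus of $f$ has codimension at most $n+1$, provided that $n\le 3$. This bound is the Zariski–Nagata theorem when $n=0$, and it is due to Dolgachev for local complete intersections. The result is sharp: it fails for $n=4$, even if $X$ is Gorenstein and factorial, and it fails for $n=2$ if $X$ is only normal. As an application, the discriminant of a smoothing of an isolated Gorenstein singularity of dimension at most three, over a smooth base, is a hypersurface.

## 1. Introduction

For a dominant morphism $f\colon X\to Y$ of relative dimension $n=\dim X-\dim Y$, we denote by $\operatorname{Sing}(f)$ the set of points where $f$ is not smooth. If $X$ and $Y$ are manifolds, this is a determinantal locus, and its components have codimension at most $n+1$. If $X$ is singular there is no such description. Nevertheless, the Zariski–Nagata theorem gives the same bound for finite morphisms as soon as $X$ is normal. This leads to the following question, stated in this form by de Jong in [2, 3].

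**Question 1.1** (Purity). Assume that $X$ is normal and $Y$ is smooth. Does every irreducible component of $\operatorname{Sing}(f)$ have codimension at most $n+1$ in $X$?

The answer is affirmative for $n=0$, by theorems of Zariski–Nagata, van der Waerden and Gabber (see [3]). The case $n=1$ is the subject of [2]. In any relative dimension, Dolgachev proved the bound for local complete intersections [1]. Källström extended his result and gave weaker bounds that depend on the Betti numbers of $\Omega_X$ (see [9]). For $n\ge2$ some hypothesis beyond normality is needed, as a well known family of surfaces shows (Example 2.1). We know of no positive answer for $n\geq 2$ outside the setting of complete intersections.

In this paper we find the optimal bound on $n$ under which Question 1.1 has a positive answer for $\mathbb Q$-Gorenstein complex varieties. **If $K_X$ is $\mathbb Q$-Cartier, the answer is affirmative for $n\le3$** (Theorem 3.3), **and it is negative for $n=4$** (Example 2.2). We do not assume that $X$ is Cohen–Macaulay, nor that $f$ is flat or proper. The theorem also applies in any relative dimension to the components that have codimension at most three in the fibres.

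In Section 2 we study morphisms to $\mathbb C^c$, $c\ge2$, with an isolated critical point. We show that the volumes of the Milnor fibres are bounded, which forces the special fibre to have canonical singularities. This is enough for $n\le2$. For $n=3$ we also have to show that the special fibre is terminal. To do so, we move a curve in the base away from the critical value, so that the family over it has no critical points. The same device is used by Giménez Conejero and Nuño-Ballesteros in [5, Section 3], following Goryunov [6], to study bifurcation sets of map germs by means of homology. Here we use it to identify a contact structure, and we conclude with McLean's theorem on Reeb orbits and discrepancies [11].

In Section 3 we reduce the general case to that of an isolated critical point. The difficulty is that slicing $X$ usually creates new critical points. We prove that this does not happen along a component that violates the bound. We finish with the application to discriminants.

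All varieties are complex algebraic, and $\mathbb Q$-Gorenstein means normal with $\mathbb Q$-Cartier canonical divisor. We refer to [10] for discrepancies and for canonical and terminal singularities, and to [11] for the notions of contact geometry that we use.

## 2. Isolated critical points and the Milnor fibre

Throughout this section $X\subset\mathbb C^r$ is a normal affine variety of dimension $n+c$ that contains the origin, with $c\ge2$. We consider a morphism $f\colon X\to\mathbb C^c$ that is smooth on $X-\{0\}$ and satisfies $f(0)=0$. We denote its scheme-theoretic fibres by $X_y$, and we shrink $X$ around the origin when needed.

The origin has codimension $n+c>n+1$, so Question 1.1 asks whether $f$ must be smooth there. The classical varieties with small dual variety show that this is not always so.

**Example 2.1.** Let $X$ be the variety of $2\times k$ matrices of rank at most one, with rows $a$ and $b$ and $k\ge3$. Let
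$$f=(a_2-b_1,\dots,a_k-b_{k-1}).$$
A linear form that is conormal to $X$ at a non-zero point is given by a matrix of rank at most one. Every non-zero combination of the components of $f$ has rank two, so $\operatorname{Sing}(f)=\{0\}$. Here $n=2$ and the codimension $k+1$ is arbitrarily large. This is a well known deformation of the cone over the rational normal curve (cf. [12]), and $X$ is not $\mathbb Q$-Gorenstein.

**Example 2.2.** Let $X\subset\bigwedge^2\mathbb C^5$ be the cone over the Grassmannian $G(2,5)$. It is Gorenstein and factorial, of dimension $7$. A skew form is conormal to $X$ at $e_1\wedge e_2$ if and only if $e_1$ and $e_2$ lie in its kernel, and then it has rank at most two. Such forms have codimension three among all skew forms. Hence three general skew forms define a map $f\colon X\to\mathbb C^3$ with $\operatorname{Sing}(f)=\{0\}$. Here $n=4$, and the codimension is $7>n+1$.

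Until Theorem 2.9 we assume that $n\ge1$ and that there is a nowhere vanishing regular $(n+c)$-form $\Omega$ on $X-\{0\}$. We write
$$\Omega=df_1\wedge\dots\wedge df_c\wedge\eta,$$
so $\eta$ restricts to a nowhere vanishing $n$-form on the smooth part of each fibre.

Let $\rho=|z|^2$. Take $\varepsilon>0$ such that $\rho$ has no critical points on $X_0\cap\{0<\rho\le\varepsilon\}$. Then take a ball $D\subset\mathbb C^c$ centred at $0$, so small that $(f,\rho)$ is a submersion on the *collar*
$$f^{-1}(D)\cap\{\varepsilon/2\le\rho\le\varepsilon\}.$$
The Milnor fibres $F_y=X_y\cap\{\rho\le\varepsilon\}$ form a locally trivial fibration over $D^*=D-\{0\}$. The collar is a trivial fibration over the whole of $D$.

**Lemma 2.3.** *The integrals $\int_{F_y}|\eta|^2$, $y\in D^*$, are bounded near the origin.*

*Proof.* Fix a smooth trivialisation of the collar over $D$ that preserves $\rho$. Choose a connection on the Milnor fibration over $D^*$ that agrees with this trivialisation on the collar. Let $F$ be a fixed fibre and let $\varphi_y\colon F\to F_y$ be the parallel transport along a path. We define
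$$V(y,y')=\int_F\varphi_y^*\eta\wedge\overline{\varphi_{y'}^*\eta},\qquad y,y'\in D^*.$$
Since $c\geq2$, the set $D^*$ is simply connected. A change of path therefore modifies $\varphi_y$ by an isotopy that is constant on the collar. This adds to the closed form $\varphi_y^*\eta$ a term $d\sigma$, with $\sigma=0$ on the collar. By Stokes' theorem, $V$ is a well defined smooth function.

Let $v$ be the $(1,0)$ part of the horizontal lift of $\partial/\partial\bar y_k$. Since $f$ is holomorphic, $v$ is tangent to the fibres. Extend $\eta$ locally to a holomorphic $n$-form $\tilde\eta$ on $X$. The form $\iota_vd\tilde\eta$ restricts to zero on the fibres, because they have dimension $n$. Cartan's formula gives
$$\frac{\partial}{\partial\bar y_k}\,\varphi_y^*\eta=d\,\varphi_y^*(\iota_v\eta),$$
and hence
$$\frac{\partial V}{\partial\bar y_k}=\int_{\partial F}\varphi_y^*(\iota_v\eta)\wedge\overline{\varphi_{y'}^*\eta}.$$
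The right-hand side only involves the collar, so it extends smoothly to $D\times D$. By symmetry, so does $\partial V/\partial y'_k$.

Give the second factor of $D\times D$ the conjugate complex structure. We have shown that $\bar\partial V$ extends to a smooth $(0,1)$-form on $D\times D$, which is $\bar\partial$-closed by continuity. Write it as $\bar\partial V_1$, with $V_1$ smooth on $D\times D$. Then $V-V_1$ is holomorphic outside an analytic subset of codimension $c\ge2$, so it extends holomorphically. Thus $V$ is bounded near $(0,0)$. Up to a constant, $V(y,y)$ is the integral in the statement. ∎

**Corollary 2.4.** *The morphism $f$ is flat at the origin, and $X$ and $X_0$ are Gorenstein there. If $n=1$, then $X_0$ is smooth. If $n\ge2$, then $X_0$ is normal and has canonical singularities.*

*Proof.* By Lemma 2.3 and Fubini's theorem, $\Omega$ is square integrable near the origin. Hence it is regular on a resolution, and $X$ has canonical singularities. These are rational [10, Theorem 5.22], so $X$ is Cohen–Macaulay and therefore Gorenstein.

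The fibre $X_0$ has dimension $n$, so $f$ is flat. It follows that $X_0$ is Gorenstein and reduced, and that $\eta$ generates its dualising sheaf. If $n\geq2$, it is normal by Serre's criterion.

Every compact subset of $F_0-\{0\}$ is a smooth limit of subsets of the nearby fibres. By Lemma 2.3, $\eta$ is square integrable on $F_0-\{0\}$, so it is regular on a resolution of $X_0$. For $n\ge2$ this means that $X_0$ is canonical. For $n=1$ it means that the delta invariant is zero. ∎

To go further we use the contact structure on the link $L$ of an isolated singularity of dimension $m$. Assume that $H^1(L;\mathbb Q)=0$ and that the canonical bundle is trivial. A closed Reeb orbit $\gamma$ of a contact form on $L$ has a Conley–Zehnder index $\operatorname{CZ}(\gamma)$ and a linearised return map $P_\gamma$ on the contact distribution. Its *lower SFT index* is
$$\operatorname{lSFT}(\gamma)=\operatorname{CZ}(\gamma)-\tfrac12\dim\ker(P_\gamma-\operatorname{id})+(m-3).$$
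The invariant $\operatorname{hmi}(L)$ is the supremum, over all contact forms that define the cooriented contact structure, of $\inf_\gamma\operatorname{lSFT}(\gamma)$.

**Theorem 2.5** (McLean [11, Theorem 1.1]). *Let $(A,0)$ be a normal $\mathbb Q$-Gorenstein isolated singularity whose link $L$ satisfies $H^1(L;\mathbb Q)=0$, and let $\operatorname{md}(A,0)$ be its minimal discrepancy. If $\operatorname{md}(A,0)\ge0$, then $\operatorname{hmi}(L)=2\operatorname{md}(A,0)$. Otherwise $\operatorname{hmi}(L)<0$.*

We apply this theorem to the varieties
$$\mathcal X_N=\big\{(z,t)\in X\times\mathbb C:\ f(z)=(t^N,0,\dots,0)\big\},\qquad N\ge1.$$
The function $t$ is flat on $\mathcal X_N$, it is smooth away from the origin, and its special fibre is $X_0$. So $\mathcal X_N$ is a normal Gorenstein isolated singularity of dimension $n+1$. Its canonical sheaf is generated by $dt\wedge\eta$.

**Lemma 2.6.** *For each $N$ there are a Milnor fibre $F$ of $f$ and a strictly plurisubharmonic Morse function $h\colon F\to(-\infty,1]$, with regular level $\partial F=h^{-1}(1)$, such that the link of $\mathcal X_N$ is contactomorphic to*
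$$L=\big\{(z,w)\in F\times\mathbb C:\ h(z)+|w|^2=1\big\}.$$

*Proof.* Along a real analytic arc leaving the origin in $\mathcal X_N$, the functions $\rho$ and $|t|^2$ are non-decreasing for small values of the parameter, and their sum is increasing. By the curve selection lemma, we can take $\varepsilon$ and $t_0$ so small that no combination of $d\rho$ and $d|t|^2$ with positive coefficients vanishes at a point of
$$\big(\mathcal X_N-\{0\}\big)\cap\{\rho\le\varepsilon,\ |t|\le t_0\}.$$
Take $a>0$ smaller than $t_0^N$ and than the radius of $D$. For $s\in[0,1]$, let
$$W_s=\big\{(z,w)\in X\times\mathbb C:\ f(z)=\big((1-s)\,a\,w^N,\ sa,\ 0,\dots,0\big)\big\}.$$
For $s>0$ the curve that defines $W_s$ misses the critical value. Therefore $W_s$ is smooth and $w$ is a submersion on it, except at the origin of $W_0$.

Let $\chi$ be a smooth convex function that vanishes on $(-\infty,\varepsilon/2]$, has positive derivative on $(\varepsilon/2,\infty)$ and satisfies $\chi(\varepsilon)=1$. For $\sigma\ge0$, put
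$$h=\chi(\rho)+\sigma\rho,\qquad\Phi=h+|w|^2.$$
We claim that $1$ is a regular value of $\Phi|_{W_s}$ for all $s$, if $\sigma$ is small. By compactness it is enough to check this for $\sigma=0$. Consider a point where $\Phi=1$. If $\rho>\varepsilon/2$, then $z$ lies in the collar, and $\Phi$ has non-zero derivative along the fibre of $w$. If $\rho\le\varepsilon/2$, then $|w|=1$ and $d\Phi=d|w|^2\ne0$. This proves the claim.

Fix a small $\sigma>0$, so that $\Phi$ is strictly plurisubharmonic. The sets $L_s=W_s\cap\Phi^{-1}(1)$ form a smooth family of compact strictly pseudoconvex hypersurfaces. They are all contactomorphic, by Gray's stability theorem.

The substitution $t=a^{1/N}w$ identifies $W_0$ with $\mathcal X_N$. By our first choice, $\Phi$ has no critical points on $W_0\cap\{0<\Phi\le1\}$. Near the origin $\Phi=\sigma\rho+|w|^2$ is a squared Hermitian norm, so $L_0$ is contactomorphic to the link of $\mathcal X_N$.

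Finally, $W_1=X_y\times\mathbb C$ with $y=(0,a,0,\dots,0)$. Thus $L_1$ has the required form, with $F=X_y\cap\{h\le1\}$. A small perturbation of $h$ in the interior of $F$ makes it a Morse function and does not change the contact structure. ∎

The manifold $L$ bounds a subcritical Stein domain. The short Reeb orbits on such boundaries were computed by Yau [15]. Theorem 2.5 requires a bound for all the orbits of a single contact form, so we give the argument.

**Lemma 2.7.** *If $n\ge2$, the manifold $L$ of Lemma 2.6 satisfies $H^1(L;\mathbb Q)=0$ and $\operatorname{hmi}(L)\ge n$.*

*Proof.* The critical points of $h$ have index at most $n$. So the domain $\{h+|w|^2\le1\}$, which retracts to $F$, is obtained from a collar of $L$ by attaching handles of index at least $n+2$. Hence $H^1(L;\mathbb Q)=H^1(F;\mathbb Q)$. This group is zero, because $F$ is the Milnor fibre of a smoothing of the normal isolated singularity $X_0$ (see [7]). In particular, we may compute all indices with the trivialisation of the canonical bundle induced by $\eta\wedge dw$.

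Consider on $F\times\mathbb C$ the Liouville form $\lambda=-d^c(h+|w|^2)$. Its Liouville field $Z$ is the gradient of $h+|w|^2$ for the associated Kähler metric. For $0<\kappa\le1$, put
$$H_\kappa=\kappa(h-1)+|w|^2,\qquad L_\kappa=H_\kappa^{-1}(0).$$
On $L_\kappa$ we have $dH_\kappa(Z)=\kappa|\nabla h|^2+|w|^2>0$. So $\lambda$ restricts to a contact form on $L_\kappa$, and its kernel $\xi$ is isomorphic to the contact structure of $L$, by Gray's theorem.

The Reeb flow on $L_\kappa$ is a reparametrisation of the Hamiltonian flow of $H_\kappa$. After a constant rescaling of time, the latter is
$$(z,w)\longmapsto\big(\psi_{\kappa\tau}(z),\,e^{2\pi i\tau}w\big),$$
where $\psi$ is the flow of a fixed positive multiple of $i\nabla h$. Since $F$ is compact, there is $T_0>0$ such that $\psi$ has no non-constant periodic orbit of period at most $T_0$. We may also assume that the linearisation of $\psi_\tau$ at each critical point of $h$ does not have the eigenvalue $1$ for $0<\tau\le T_0$. Let $\gamma$ be a closed orbit in $L_\kappa$, of period $T$ for the flow above.

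Assume first that $\kappa T\le T_0$. Then $z$ is constantly equal to a critical point $p$ of $h$. Hence $w\neq0$ and $T$ is a positive integer. Along $\gamma$ we have $\xi=T_pF$, and $\gamma$ is non-degenerate. In a constant frame of $T_pF$, the linearised flow has index $n-\operatorname{ind}(p)$, which is half the signature of the Hessian of $h$. The trivialisation of the canonical bundle of $\xi$ is $w\eta$, up to a constant. It turns $T$ times with respect to the constant frame, so
$$\operatorname{CZ}(\gamma)=2T+n-\operatorname{ind}(p).$$
Therefore
$$\operatorname{lSFT}(\gamma)=2T+2n-2-\operatorname{ind}(p)\ge n.$$

Assume now that $\kappa T>T_0$. We use the mean index $\Delta$ of a path of symplectic matrices (see [14]). It is continuous, invariant under conjugation and additive under direct sums, and it differs from the Conley–Zehnder index by a bounded amount. Being a quasimorphism, it is bounded by a constant times $1+\int|B|$ on the solution of $A'=BA$, $A(0)=\operatorname{id}$.

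Let $R$ be the Hamiltonian field of $H_\kappa$. The linearised Hamiltonian flow fixes $R$ and preserves $dH_\kappa$. On $TL_\kappa/\langle R\rangle\cong\xi$ it induces the linearised Reeb flow. So it is block triangular in the splitting
$$\langle R\rangle\oplus\xi\oplus\big\langle Z/dH_\kappa(Z)\big\rangle,$$
with outer diagonal blocks equal to $1$. Conjugating by $\operatorname{diag}(s,\operatorname{id},s^{-1})$ and passing to the limit removes the off-diagonal blocks. Thus $\Delta(\gamma)$ is the mean index of the linearised flow on $TF\oplus\mathbb C$.

The second summand contributes $2T$. For the first one, fix a unitary connection on $TF$ that preserves $\eta/|\eta|$. Take a parallel frame along the orbit, and close it up by a path of bounded length in $SU(n)$. In this frame the linearisation of $\psi$ solves $A'=BA$ with $\int|B|\le C_1(1+\kappa T)$. We obtain
$$\operatorname{lSFT}(\gamma)\ge2T-C_2(1+\kappa T),$$
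where $C_1$ and $C_2$ do not depend on $\kappa$ or $\gamma$. If $\kappa\le1/C_2$, this is at least $T_0/\kappa-C_2$, which exceeds $n$ for $\kappa$ small.

So, for small $\kappa$, every closed Reeb orbit in $L_\kappa$ has lower SFT index at least $n$. ∎

**Proposition 2.8.** *If $n\ge3$, then $X_0$ has terminal singularities.*

*Proof.* Take a log resolution of the pair $(\mathcal X_1,X_0)$ that is an isomorphism away from the origin and such that the preimage of the origin is a divisor. The strict transform $\widetilde X_0$ is a resolution of $X_0$. Let $E\subset\widetilde X_0$ be an exceptional prime divisor, with discrepancy $b$ over $X_0$. It suffices to show that $b>0$.

At a general point of $E$ there are coordinates $w_1,\dots,w_{n+1}$ such that $\widetilde X_0=\{w_2=0\}$, the exceptional divisor is $G=\{w_1=0\}$, and $t=w_1^Nw_2$ for some $N\geq1$. The form $\frac{dt}t\wedge\eta$ has residue $\eta$ along $\widetilde X_0$, which vanishes to order $b$ along $E$. Hence $\frac{dt}t\wedge\eta$ vanishes to order $b$ along $G$.

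Now make the base change $t=\tau^N$ and normalise. We get a birational model of $\mathcal X_N$. Over a general point of $G$ it is étale over the previous model, and $\tau$ is a local equation of a divisor $G'$ lying over $G$. The generator
$$d\tau\wedge\eta=\frac\tau N\cdot\frac{dt}t\wedge\eta$$
of the canonical sheaf of $\mathcal X_N$ vanishes to order $b+1$ along $G'$. Since the centre of $G'$ is the origin,
$$\operatorname{md}(\mathcal X_N,0)\le b+1.$$
On the other hand, Lemmas 2.6 and 2.7 and Theorem 2.5 give $2\operatorname{md}(\mathcal X_N,0)\ge n$. Therefore
$$b\ge\frac n2-1>0.\qquad∎$$

We now drop the assumptions that $n\geq1$ and that $\Omega$ exists.

**Theorem 2.9.** *Let $X$ be a $\mathbb Q$-Gorenstein variety of dimension $n+c$, with $0\le n\le3$ and $c\ge2$. If $f\colon X\to\mathbb C^c$ is smooth away from one point, then it is smooth.*

*Proof.* We keep the previous notation. If $n=0$, then $f$ is quasi-finite and the statement is the Zariski–Nagata theorem. Let $n\ge1$, and assume first that $K_X$ is Cartier, so that $\Omega$ exists near the origin.

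We claim that $X_0$ has embedding dimension at most $n+1$.

- For $n=1$ it is smooth, by Corollary 2.4.
- For $n=2$ it is canonical, by the same corollary, so it is smooth or a Du Val singularity [10, Theorem 4.20].
- For $n=3$ it is Gorenstein and terminal, by Proposition 2.8. So it is smooth or a compound Du Val singularity, by a theorem of Reid ([13], see also [10, Corollary 5.38]).

Thus $n+1$ functions, together with $f$, embed the analytic germ $(X,0)$ as a hypersurface $g(z,y)=0$ in $\mathbb C^{n+1}\times\mathbb C^c$. The set $\operatorname{Sing}(f)$ is given by the $n+2$ equations
$$g=\frac{\partial g}{\partial z_1}=\dots=\frac{\partial g}{\partial z_{n+1}}=0.$$
If it contained the origin, it would have dimension at least $c-1\ge1$ there. Hence $f$ is smooth.

In general, let $m$ be the index of $K_X$ at the origin and let $\pi\colon X'\to X$ be the index one cover [10, Definition 5.19]. There is a single point over the origin, and the group $\mu_m$ acts freely on its complement. By the previous case, $f\circ\pi$ is smooth. It is also invariant, so the fixed locus of $\mu_m$ is smooth over $\mathbb C^c$ and has dimension at least $c$. This is only possible if $m=1$. ∎

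**Remark 2.10.** The inequality $b\ge n/2-1$ in Proposition 2.8 cannot be improved. In Example 2.2, $X_0$ is the cone over the quintic del Pezzo threefold, and blowing up its vertex gives $b=1$. For cones over projective manifolds and linear maps $f$, the inequality can be compared with Ein's description of the lines on a manifold with small dual variety [4].

## 3. Non-smooth locus and discriminant

In this section $f\colon X\to Y$ is a dominant morphism of relative dimension $n$, with $X$ normal and $Y$ smooth. We fix an irreducible component $Z$ of $\operatorname{Sing}(f)$ and put
$$d=\dim Z,\qquad c=\operatorname{codim}_Y\overline{f(Z)},\qquad e=d-\dim\overline{f(Z)}.$$
Then $\operatorname{codim}_XZ=n+c-e$. So $Z$ violates the bound of Question 1.1 exactly when $c\ge e+2$.

We work near a general point of $Z$. We may assume that $X\subset\mathbb C^r$ is affine, that $\operatorname{Sing}(f)=Z$, and that $Z$ is smooth. We may also assume that $Y$ has étale coordinates $(y,v)$, where $y=(y_1,\dots,y_c)$ are equations of $\overline{f(Z)}$. We regard $y$ and $v$ as functions on $X$. Choose regular functions $u=(u_1,\dots,u_e)$ on $X$ such that $(v,u)\colon Z\to\mathbb C^d$ is étale, shrinking $X$ again if necessary.

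The fibres of $(v,u)$ are slices transverse to $Z$. We would like the restriction of $y$ to such a slice to have an isolated critical point. This is false in general.

**Example 3.1.** Let $f(z,u,t)=(z^2+ut,\ t)$. Then $Z$ is the $u$-axis, $c=2$ and $e=1$. The restriction of $f$ to a slice $u=\text{constant}$ is critical along the whole line $z=0$.

In this example $c=e+1$. The next lemma shows that the problem disappears when $Z$ is smaller than expected.

**Lemma 3.2.** *If $c\ge e+2$, then $(y,v,u)\colon X\to\mathbb C^{c+d}$ is a submersion on $X-Z$ in a neighbourhood of a general point of $Z$.*

*Proof.* The case $e=0$ is clear, so let $e\geq1$. Consider the set
$$P^\circ=\big\{(z,[\alpha:\beta:\zeta])\in(X-Z)\times\mathbb P^{c+d-1}:\ \alpha\cdot dy+\beta\cdot dv+\zeta\cdot du=0\text{ on }T_zX\big\}.$$
It is the zero locus of a section of a vector bundle of rank $\dim X$. So all its components have dimension at least $c+d-1$. Suppose that the lemma is false. Then the closure $P\subset X\times\mathbb P^{c+d-1}$ of one of these components has points over a general point $x\in Z$.

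We first locate the zeros of $\zeta$. On $P^\circ$ we have $\zeta\ne0$, because $f$ is a submersion on $X-Z$. At a general point $x$ of $Z$, the pair $(X-Z,Z)$ satisfies Whitney's condition (a), by [16]. Hence, at each point of $P$ over $x$, the covector $\alpha\cdot dy+\beta\cdot dv+\zeta\cdot du$ vanishes on $T_xZ$. Since $y$ vanishes on $Z$ and $(v,u)$ is étale on $Z$, we get $\beta=\zeta=0$ at these points.

Let $S$ be the fibre of $(v,u)$ through $x$. We shrink $X$ so that $S\cap Z=\{x\}$. Let $\Lambda$ be an irreducible component of $P\cap(S\times\mathbb P^{c+d-1})$ that has a point over $x$. Then
$$\dim\Lambda\ge\dim P-d\ge c-1\ge e+1.$$
As $x$ is general, the fibre of $P$ over $x$ has dimension at most $\dim P-1-d$. So $\Lambda$ is not contained in this fibre. Moreover, the zero locus of $\zeta$ on $\Lambda$ is exactly the fibre of $\Lambda$ over $x$.

Let $\widetilde\Lambda$ be the normalisation of the closure of the graph of
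$$\big([\zeta],[z-x]\big)\colon\Lambda\dashrightarrow\mathbb P^{e-1}\times\mathbb P^{r-1}.$$
On $\widetilde\Lambda$, the equations $\zeta=0$ and $z=x$ define effective Cartier divisors $E$ and $A$. They have the same support, namely the fibre over $x$. This fibre is projective and finite over
$$\mathbb P^{c+d-1}\times\mathbb P^{e-1}\times\mathbb P^{r-1}.$$
If $H$ is the pullback of the hyperplane class of the first factor, then the pullbacks of the other two hyperplane classes are $H-E$ and $-A$.

Let $q>0$ be the largest of the ratios $\operatorname{ord}_GE/\operatorname{ord}_GA$, where $G$ runs over the components of the fibre. Choose a component $G$ where it is attained. Then $B=qA-E$ is an effective $\mathbb Q$-Cartier divisor that does not contain $G$.

We have $\dim G\ge e$, so all the non-empty fibres of $G\to\mathbb P^{e-1}$ have positive dimension at every point. Take a complete irreducible curve $C$ in one of them, passing through a point outside the support of $B$. Then $(H-E)\cdot C=0$ and $B\cdot C\ge0$, so
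$$0\le H\cdot C=E\cdot C=q\,A\cdot C-B\cdot C\le q\,A\cdot C\le0.$$
Thus $H$, $H-E$ and $-A$ all have degree zero on $C$. This means that $C$ is contracted by a finite map, which is absurd. ∎

We can now prove the main result.

**Theorem 3.3.** *Let $f\colon X\to Y$ be a dominant morphism of relative dimension $n$, with $X$ normal and $Y$ smooth. Let $Z$ be an irreducible component of $\operatorname{Sing}(f)$, and let $e$ be the dimension of the general fibre of $Z\to\overline{f(Z)}$. If $X$ is $\mathbb Q$-Gorenstein at a general point of $Z$ and $n-e\le3$, then*
$$\operatorname{codim}_XZ\le n+1.$$
*In particular, Question 1.1 has a positive answer whenever $X$ is $\mathbb Q$-Gorenstein and $n\le3$.*

*Proof.* Assume, by contradiction, that $c\ge e+2$. Shrink $X$ so that a multiple of $K_X$ is trivial. Let $x\in Z$ be a general point and let $S$ be the scheme-theoretic fibre of $(v,u)\colon X\to\mathbb C^d$ through $x$.

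Since $Z$ dominates $\mathbb C^d$, the slice $S$ is a general fibre of a morphism from a normal variety in characteristic zero. So it is normal, of dimension
$$\dim X-d=(n-e)+c\geq2.$$
By Lemma 3.2, after shrinking around $x$, the slice $S-\{x\}$ is smooth and $y\colon S\to\mathbb C^c$ is a submersion on it. In particular, $n-e\ge0$. By adjunction, a power of the canonical bundle of $S-\{x\}$ is trivial, so $S$ is $\mathbb Q$-Gorenstein.

Theorem 2.9 now shows that $y\colon S\to\mathbb C^c$ is smooth at $x$. As $S$ has codimension $d$ and is defined by $d$ equations, $X$ is smooth at $x$ and $(y,v,u)$ is a submersion there. Hence $f$ is smooth at $x$, which contradicts $x\in Z$. ∎

The discriminant of a deformation of an isolated singularity is the germ of the set of parameters whose fibre is singular near the given point. For complete intersections it is classically a hypersurface (see [8]). In Example 2.1 it is a single point. Theorem 3.3 rules this out for Gorenstein singularities of low dimension.

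**Corollary 3.4.** *Let $f\colon(X,x)\to(Y,y)$ be a flat algebraic deformation of an isolated singular point of dimension $n$, with $1\le n\le3$. Assume that $Y$ and the general fibre are smooth. If the singularity is Gorenstein or, more generally, if $X$ is $\mathbb Q$-Gorenstein, then the discriminant of $f$ is a hypersurface of pure dimension.*

*Proof.* The analytic germ of $\operatorname{Sing}(f)$ at $x$ is finite over a proper subgerm of $(Y,y)$, so it has codimension at least $n+1\ge2$ in $X$. If the special fibre is Gorenstein, then so is $X$, and $X$ is normal by Serre's criterion. In either case Theorem 3.3 applies, so every component of $\operatorname{Sing}(f)$ through $x$ has dimension exactly $\dim Y-1$. The same holds for their images, by finiteness. ∎

**Remark 3.5.** Examples 2.1 and 2.2 show that neither the $\mathbb Q$-Gorenstein hypothesis nor the bound $3$ can be removed from Theorem 3.3 or Corollary 3.4. For $n\geq4$, we do not know whether the codimension of the components of $\operatorname{Sing}(f)$ is bounded by a function of $n$ when $X$ is $\mathbb Q$-Gorenstein. Lemma 3.2 reduces this problem to isolated critical points. Our proof is transcendental and says nothing about positive or mixed characteristic.
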